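\documentclass[10pt,twoside]{amsart}
\usepackage{amssymb,amsmath,a4wide}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\renewcommand{\AA}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{num}[thm]{}
\theoremstyle{remark}
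\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{thm}

\title{Nori connectivity in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Nori's connectivity theorem in characteristic $p$ for absolute rigid
cohomology and, with integral coefficients, for logarithmic de Rham--Witt
cohomology. The base change may be wildly ramified. The main step is a bound on
the Frobenius slopes of the rigid cohomology of an open variety, which takes the
place of mixed Hodge theory. It follows that the Green--Voisin theorem on the
Abel--Jacobi map of a generic hypersurface holds in every characteristic, for
$\ell$-adic cohomology and with the same bound on the degree. We also extend
Nori's theorem on Griffiths groups to characteristic $p$.
\end{abstract}

\maketitle

\section*{Introduction}

At the end of the 1980s, Green and Voisin showed that the Abel--Jacobi map of a
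very general complex hypersurface of dimension $2r-1\geq3$ and degree
$d\geq2+4/(r-1)$ has torsion image \cite{Gre89}, \cite[Ch.~7]{Voi03}. Nori then
found the general principle behind this result \cite{Nor93}. Let $X$ be a smooth
projective complex variety, and let $Y_S\subset X\times S$ be the universal
family of $n$-dimensional complete intersections in $X$ of a fixed large
multidegree. His connectivity theorem states that
\[
H^q(X_T,Y_T;\QQ)=0\qquad(q\leq2n)
\]
for \emph{every} smooth morphism $T\to S$. The freedom in $T$ is essential,
because a cycle on the geometric generic fiber only exists after a base change
over which one has no control. Nori deduced that Griffiths groups contain
non-torsion classes which no Abel--Jacobi map detects. Effective bounds were
given in \cite{Par94,Nag02,Voi02}, and a logarithmic version appeared recently
\cite{Agu26}. All these results are in characteristic zero.

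What remains true in characteristic $p$? Monodromy arguments give the
Noether--Lefschetz theorem and a form of Griffiths' theorem
\cite[XIX, XX]{SGA7}. To our knowledge, neither the Green--Voisin theorem nor
any form of Nori's theorem beyond the Noether--Lefschetz range was known. They do
not follow by specialization: cycles need not lift, and a lift of a wildly
ramified covering need not have the same cohomology. Nori's proof has two steps.
A coherent vanishing theorem kills the upper half of the Hodge filtration, and
Hodge symmetry kills the rest. The second step has no evident analogue.

We get around it with Frobenius slopes. D\'eglise and Mazzari \cite{DM15} build
$p$-adic absolute cohomologies as homotopy limits of motivic ring spectra, so
that regulators and descent come with the construction. Their \emph{absolute
rigid cohomology} $H^q_\phi(-,r)$ is the homotopy fiber of $1-\phi/p^r$ on rigid
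cohomology. Such a fiber sees only one slope of Frobenius. Its vanishing
therefore needs only a one-sided bound on slopes, and we show that the coherent
vanishing theorem provides such a bound.

Let $S^\sm$ be the $\FF_p$-scheme of equations of smooth complete intersections
of dimension $n\geq1$ and multidegree $(d_1,\dots,d_c)$ in $\PP=\PP^{n+c}$. Put
$d=\min d_j$.

\begin{thmA}[cf. Th.~\ref{thm:integral}, Th.~\ref{thm:rigid} and
Cor.~\ref{cor:absolute}]
Assume $c(d-1)\geq2n$. For any smooth morphism $T\to S^\sm$ and any $q\leq2n$,
the following properties hold.
\begin{enumerate}
\item \emph{Slopes}.-- The slopes of Frobenius on $H^q_\rig(\PP_T,Y_T)$ are at
most $q-n-1$.
\item \emph{Connectivity}.-- $H^q_\phi(\PP_T,Y_T;r)=0$ for all $r\in\ZZ$.
\item \emph{Integral connectivity}.-- $H^q(\PP_T,Y_T;\ZZ_p(r))=0$ for
$r\geq\max(1,q-n)$.
\end{enumerate}
For $d$ large, point (3) holds with $\PP$ replaced by any smooth projective
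variety over a perfect field of characteristic $p$.
\end{thmA}

Point (3) contrasts with the complex case, where connectivity fails for integral
coefficients. A refinement of point (1), combined with weights and zeta
functions, gives a statement in $\ell$-adic cohomology.

\begin{thmB}[cf. Th.~\ref{thm:GV}]
Assume $n=2r-1\geq3$ and $(r+c-2)\,d\geq2r+c+1$. Let $L$ be a finitely generated
extension of the function field of $S^\sm$, and let $\ell\neq p$. Then the
Abel--Jacobi map
\[
\CH^r(Y_L)_{\hom}\longrightarrow H^1\big(L,H^n(Y_{\bar L},\QQ_\ell(r))\big)
\]
is zero.
\end{thmB}

For hypersurfaces the hypothesis reads $d\geq2+4/(r-1)$. So the Green--Voisin
theorem holds in all characteristics, including $p=2$ and $p\mid d$, in its
original range. We give two more applications. Nori's theorem on Griffiths groups
holds in characteristic $p$ (Th.~\ref{thm:griffiths}). And on a generic
hypersurface of degree $d\geq2n$, the $p$-part of $d$ divides the degree of each
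curve defined over the separable closure of the ground field
(Th.~\ref{thm:degree}).

We do \emph{not} prove that the geometric groups $H^q_\rig(\PP_T,Y_T)$, or their
$\ell$-adic analogues, vanish for all $q\leq2n$. Proposition~\ref{prop:ladic}
records what we obtain in that direction. In particular, the rigid statement
follows if the characteristic polynomials of Frobenius on these groups have
rational coefficients.\footnote{See \cite{vDdB20} for questions of this kind. A
preprint on the Tate conjecture in positive characteristic has just appeared
\cite{Sun26}. We have not checked it, and nothing here depends on it.}

\medskip

The text is organized as follows. Section~1 contains two general criteria. The
first turns the vanishing of Hodge cohomology into a divisibility property of
Frobenius on crystalline cohomology, following Mazur and Nygaard
\cite{Maz73,Nyg81}. This does not bound the slopes of rigid cohomology directly,
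because for open varieties the map from rigid to crystalline cohomology need not
be injective \cite{CDA}. The second criterion (Prop.~\ref{prop:slopes}) bridges
this gap and is the main new tool. It uses the left inverse of Frobenius
introduced by Dwork and Monsky \cite{Mon71}.

In Section~2 we prove the coherent vanishing theorem. The method is that of Green
and Nori, arranged so as to work in any characteristic. Theorem~A follows.
Section~3 contains the applications.

Varieties are separated and of finite type. A \emph{smooth pair} $(X,Y)$ is a
closed immersion $Y\subset X$ of smooth varieties, and its cohomology is that of
the fiber of the restriction map. We put
$\Omega^a_{X,Y}=\ker(\Omega^a_X\to\Omega^a_Y)$. The valuation $v$ on $\bar\QQ_p$
satisfies $v(p)=1$. Over $\FF_p$, a \emph{slope} is the valuation of an
eigenvalue of Frobenius.

\section{Absolute cohomologies}

We first recall the cohomology theories that we use. Then we prove the two
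criteria.

\subsection{The absolute rigid spectrum}

\begin{num}\label{num:DM}
For a smooth $\FF_p$-variety $Z$, the group $H^q_\rig(Z)$ is a finite
dimensional $\QQ_p$-vector space with a linear automorphism $\phi$
\cite{Ber97}. In \cite[\S\S3.3, 3.4]{DM15} rigid cohomology is represented by a
motivic ring spectrum $\E_\rig$. A second ring spectrum $\E_\phi$ is defined
there as the homotopy equalizer of the identity and the normalized Frobenius of
$\E_\rig$. It represents $H^q_\phi(Z,r)$. We need the following consequences
\cite[\S\S2, 3.4]{DM15}.
\begin{enumerate}
\item There is a long exact sequence
\[
\cdots\to H^q_\phi(Z,r)\to H^q_\rig(Z)\xrightarrow{1-\phi/p^r}H^q_\rig(Z)
\to H^{q+1}_\phi(Z,r)\to\cdots .
\]
It is functorial in the motive of $Z$, so it exists for smooth pairs too.
\item There is a regulator from rational motivic cohomology to $H_\phi$,
compatible with pullbacks and products. The projective bundle formula holds.
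\item Both theories satisfy h-descent. In particular open coverings give \v Cech
spectral sequences, and finite universal homeomorphisms induce isomorphisms.
\end{enumerate}
\end{num}

\begin{num}\label{num:weights}
\textit{Weights}.-- Let $H^q(Z)$ denote either $H^q_\rig(Z)$ or
$H^q(Z_{\bar\FF_p},\QQ_\ell)$, and let $\phi$ be the (geometric) Frobenius. The
eigenvalues of $\phi$ on $H^q(Z)$ are Weil numbers of weight $\geq q$
\cite{Del80,Chi98,Nak12}. Hence, for a smooth pair, the weights of $H^q(X,Y)$ are
$\geq q-1$.

If $Z$ has pure dimension $f$, the trace formula and Poincar\'e duality
\cite{ELS93,Ber97} give
\[
\zeta(Z,t)=\prod_q\det\big(1-tp^f\phi^{-1}\mid H^q(Z)\big)^{(-1)^{q+1}}\in\QQ(t).
\]
Fix embeddings of $\bar\QQ$ in $\bar\QQ_p$ and $\bar\QQ_\ell$. For a smooth pair
and $\alpha\in\bar\QQ$, put
\[
\mu(\alpha)=\sum_q(-1)^q\,\big(\text{multiplicity of $\alpha$ as an eigenvalue
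on }H^q(X,Y)\big).
\]
Applying the formula above to the components of $X$ and $Y$, we see that
$\mu(\alpha)$ is the same in rigid and in $\ell$-adic cohomology, and that it
only depends on the Galois conjugacy class of $\alpha$.
\end{num}

\subsection{Integral coefficients}

\begin{num}\label{num:nygaard}
Let $Z$ be smooth over a perfect field $k$ of characteristic $p$. The de
Rham--Witt complex $W\Omega^\bullet_Z$ computes crystalline cohomology. It carries
the Nygaard filtration $\iota_a:N^a\hookrightarrow N^0=W\Omega_Z^\bullet$ and
divided Frobenius maps $\phi_a:N^a\to N^0$, with $\phi\,\iota_a=p^a\phi_a$.
Multiplication by $p$ gives maps $\varpi:N^{a-1}\to N^a$ such that
\[
\phi_a\varpi=\phi_{a-1},\qquad\iota_a\varpi=p\,\iota_{a-1}.
\]
The following facts are functorial in $Z$; see \cite{Nyg81} and
\cite[\S8.1]{BMS19}.
\begin{enumerate}
\item The cone of $\varpi:N^{a-1}\to N^a$ is $\Omega_Z^{\geq a}$.
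\item The map $\phi_a$ is an isomorphism for $a>\dim Z$.
\item The fiber of $\phi_r-\iota_r:R\Gamma(Z,N^r)\to R\Gamma(Z,N^0)$ is
\[
R\Gamma(Z,\ZZ_p(r)):=R\varprojlim_m
R\Gamma_{\text{\'et}}(Z,W_m\Omega^r_{\log})[-r].
\]
\end{enumerate}
There is a cycle class $\cl:\CH^r(Z)\to H^{2r}(Z,\ZZ_p(r))$ which commutes with
pullbacks and lifts the crystalline cycle class \cite{Gro85,GL00}.
\end{num}

\begin{prop}\label{prop:crys}
Let $(X,Y)$ be a smooth pair over $k$, and let $q,s\geq0$. Assume that
$H^b(X,\Omega^a_{X,Y})=0$ whenever $a>s$ and $a+b\leq q$. Then:
\begin{enumerate}
\item $p^sH^q_\crys(X,Y)\subset\phi\big(H^q_\crys(X,Y)\big)$;
\item $H^q(X,Y;\ZZ_p(r))=0$ for all $r>s$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $H^j(N^a)$ for the cohomology of the pair with coefficients in $N^a$. Let
$j\leq q$. For $a>s$, the complex $R\Gamma(X,\Omega^{\geq a}_{X,Y})$ has no
cohomology in degrees $\leq q$. So $\varpi:H^j(N^{a-1})\to H^j(N^a)$ is
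bijective, by \ref{num:nygaard}(1). By \ref{num:nygaard}(2) and descending
induction, $\phi_a:H^j(N^a)\to H^j(N^0)$ is bijective for all $a\geq s$. The
relation $\phi\,\iota_s=p^s\phi_s$ now gives (1).

Let $r>s$, and let $U$ be the endomorphism $\iota_{r-1}\phi_{r-1}^{-1}$ of
$H^j(N^0)$. Then
\[
(\phi_r-\iota_r)\,\varpi=(1-pU)\,\phi_{r-1}.
\]
The group $H^j(N^0)$ is derived $p$-complete, and $1-pU$ is an isomorphism after
derived reduction modulo $p$. Hence $1-pU$ is bijective. So $\phi_r-\iota_r$ is
bijective in all degrees $j\leq q$, which gives (2).
\end{proof}

\subsection{A slope criterion}

\begin{num}\label{num:module}
Let $R$ be the weak completion of $\ZZ_p[x_1,\dots,x_m]$, and let $\sigma$ be the
endomorphism $x_j\mapsto x_j^p$. A \emph{Frobenius module} is a free $R$-module
$V$ of finite rank, with an integrable connection $\nabla$ and a horizontal map
$\Phi:\sigma^*V\to V$ which becomes bijective after inverting $p$. Let
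$D=V\otimes_R\Omega^\bullet_R$ be its de Rham complex, and $\hat D$ the $p$-adic
completion of $D$. Fix a basis of $V$. Elements of $D$ are then column vectors of
forms, $\Phi$ is a matrix, and Frobenius acts by
$\phi(\omega)=\Phi\,\sigma^*\omega$.

Every form is a series in the monomial forms $x^u\,\dd x_I/x_I$, where $u_j\geq1$
for $j\in I$. We give this monomial the degree $|u|=\sum u_j$. Put
\[
\psi\big(x^u\,\dd x_I/x_I\big)=
\begin{cases}p^{-|I|}\,x^{u/p}\,\dd x_I/x_I&\text{if }u\in p\ZZ^m,\\
0&\text{otherwise.}\end{cases}
\]
One checks on monomials that $\psi\dd=\dd\psi$ and
$\psi(\sigma^*\gamma\wedge\omega)=\gamma\wedge\psi(\omega)$. Hence
\[
\theta(\omega)=\psi(\Phi^{-1}\omega)
\]
is an endomorphism of the complexes $D[1/p]$ and $\hat D[1/p]$, and
$\theta\phi=1$.
\end{num}

\begin{prop}\label{prop:slopes}
Let $V$ be a Frobenius module, and let $i,s\geq0$. Assume that $H=H^i(D[1/p])$ is
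finite dimensional, and that there is an integer $\kappa\geq0$ such that
\begin{equation}\label{eq:div}
p^{\kappa+st}H^i(\hat D)\subset\phi^t\big(H^i(\hat D)\big)\qquad\text{for all }t\geq1.
\end{equation}
Then the slopes of $\phi$ on $H$ are at most $s$.
\end{prop}

\begin{proof}
Since $H$ is finite dimensional, $\theta=\phi^{-1}$ on $H$. Fix $t$ and put
$\Theta=p^{\kappa+st}\theta^t$. We will find a lattice of $H$ stable under
$\Theta$. Every eigenvalue $\alpha$ of $\phi$ then satisfies
$t\,v(\alpha)\leq\kappa+st$, and the result follows by letting $t$ grow.

\smallskip
\emph{Step 1: norms.} For $\epsilon\geq0$ and a vector $\omega$ of forms, let
$v_\epsilon(\omega)$ be the infimum of $v(\lambda)-\epsilon|u|$ over its terms
$\lambda x^u\dd x_I/x_I$. For $\epsilon>0$, the vectors with
$v_\epsilon>-\infty$ form a Banach space $D_\epsilon$, and $D[1/p]$ is the union
of these spaces. An element of $D[1/p]$ lies in $D$ if and only if $v_0\geq0$.
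The function $\epsilon\mapsto v_\epsilon(\omega)$ is decreasing and concave. Thus
\begin{equation}\label{eq:concave}
v_0(\omega)\geq0\quad\Longrightarrow\quad
v_\epsilon(\omega)\geq\tfrac1p\,v_{p\epsilon}(\omega).
\end{equation}
Fix $\epsilon>0$ so small that $v_{p\epsilon}$ is finite on $\Phi^{-1}$ and on the
matrix of $\nabla$, and that the space $Z_\epsilon$ of cocycles in
$D^i_\epsilon$ maps onto $H$. As $\psi$ divides degrees by $p$, there is a
constant $C\geq0$ with
\begin{equation}\label{eq:bounds}
v_{p\epsilon}(\nabla\eta)\geq v_{p\epsilon}(\eta)-C,\qquad
v_{p\epsilon}(\Theta\omega)\geq v_\epsilon(\omega)-C
\end{equation}
for all $\eta$ and $\omega$. There is also an integer $\nu\geq1$ with
$p^\nu\theta^t\hat D\subset\hat D$.

\smallskip
\emph{Step 2: the map $Z_\epsilon\to H$ is continuous.} For $j\geq1$, let $P_j$ be
the space of $\eta\in D^{i-1}_{\epsilon/j}$ with $\nabla\eta\in Z_\epsilon$. It is
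a Banach space for the graph norm. The kernel of $Z_\epsilon\to H$ is the union of
the $\nabla P_j$. Let $F$ be a complement of this kernel; it is finite
dimensional. By Baire's theorem, one of the maps $P_j\oplus F\to Z_\epsilon$ has
non-meager image. It is then surjective and open. Its composite with
$Z_\epsilon\to H$ is continuous, which proves the claim.

\smallskip
\emph{Step 3: primitives modulo $p^\nu$.} The complex $D/p^\nu=\hat D/p^\nu$
consists of polynomial forms. We claim that there is a constant $e_0\geq0$ such
that each coboundary of degree $\leq e$ in $D^i/p^\nu$ has a primitive of degree
$\leq e+e_0$.

Indeed, $D/p^\nu$ is finitely generated over the noetherian graded ring
$B=(\ZZ/p^\nu)[x_1^{p^\nu},\dots,x_m^{p^\nu}]$, and $\nabla$ is $B$-linear on it.
Choose finitely many coboundaries $g_l=\nabla\eta_l$ whose leading forms generate
the $B$-module of leading forms of all coboundaries. By induction on the degree, a
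coboundary of degree $\leq e$ can be written $\sum b_lg_l$ with $b_l\in B$ of
degree $\leq e$. Then $\sum b_l\eta_l$ is a primitive, and we can take for $e_0$
the largest degree of the $\eta_l$.

\smallskip
\emph{Step 4: the lattice.} For $\beta\geq0$, consider the $\ZZ_p$-module
\[
\mathcal B=\{\omega\in Z_\epsilon\ :\ v_0(\omega)\geq0,\ v_\epsilon(\omega)\geq-\beta\}.
\]
Its image in $H$ spans $H$, and is bounded by Step~2. So this image is a lattice.
We show that it is stable under $\Theta$ if $\beta$ is large.

Let $\omega\in\mathcal B$ and $\xi=\Theta\omega$. By \eqref{eq:div} we can write
$p^{\kappa+st}\omega=\phi^t\omega_1+\nabla\eta_1$ with $\omega_1,\eta_1\in\hat D$.
Applying $p^\nu\theta^t$ gives
\[
p^\nu\xi=p^\nu\omega_1+\nabla(p^\nu\theta^t\eta_1).
\]
So $p^\nu\xi$ is integral, and it is a coboundary modulo $p^\nu$. By
\eqref{eq:bounds} we have $v_{p\epsilon}(\xi)\geq-\beta-C$. The terms of $\xi$
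with non-integral coefficient therefore have degree at most
$e=(\beta+C)/(p\epsilon)$. By Step~3, there is a polynomial vector
$\eta\in D^{i-1}$ of degree $\leq e+e_0$ with $p^\nu\xi\equiv\nabla\eta$ modulo
$p^\nu$. Put
\[
\omega'=\xi-p^{-\nu}\nabla\eta .
\]
This cocycle has the same class as $\xi$ in $H$, and $v_0(\omega')\geq0$. Since
$v_{p\epsilon}(\eta)\geq-p\epsilon(e+e_0)$, the bounds \eqref{eq:bounds} give
\[
v_{p\epsilon}(\omega')\geq-\beta-C',\qquad C'=2C+\nu+p\epsilon e_0 .
\]
The constant $C'$ does not depend on $\beta$. Take $\beta\geq C'$. Then
\eqref{eq:concave} yields $v_\epsilon(\omega')\geq-2\beta/p\geq-\beta$, so that
$\omega'\in\mathcal B$.
\end{proof}

\begin{rem}
The image of $H^i(D)$ in $H$ is in general not a lattice, so its stability under
$\Theta$ would say nothing about slopes. The growth condition in the definition
of $\mathcal B$ is what makes the argument work.
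\end{rem}

\section{The universal complete intersection}

In this section $k$ is a perfect field of characteristic $p$. We fix a smooth
connected projective variety $X\subset\PP^N_k$ of dimension $e=n+c$, with
$n,c\geq1$, and positive integers $d_1,\dots,d_c$. We put $d=\min d_j$.

\subsection{Regularity}

\begin{num}
Recall that a coherent sheaf $\mathcal G$ on $\PP^N$ is \emph{$a$-regular} if
$H^i(\mathcal G(a-i))=0$ for all $i>0$. It is then $(a+1)$-regular. The tensor
product of an $a$-regular sheaf with a $b$-regular vector bundle is
$(a+b)$-regular.\footnote{See \cite[Prop.~1.8.9]{Laz04}. The proof uses linear
resolutions and does not depend on the characteristic.} For $l\geq0$, let $M_l$
be the kernel of the evaluation map $H^0(\cO(l))\otimes\cO\to\cO(l)$ on $\PP^N$.

The next lemma is due to Green \cite{Gre88} in characteristic zero; see also
\cite{BCR11}. The usual proof views exterior powers as summands of tensor powers,
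so we give another one.
\end{num}

\begin{lm}\label{lm:green}
The bundle $\Lambda^wM_l$ is $w$-regular for all $w\geq0$.
\end{lm}

\begin{proof}
We use induction on $N$, and then on $l$. The bundle $M_l$ is zero if $N=0$ or
$l=0$. Let $\Pi$ be a hyperplane and $W=H^0(\Pi,\cO(l))$. Let $M'$ be the kernel
of $W\otimes\cO\to\cO_\Pi(l)$, and let $M_\Pi$ be the analogue of $M_l$ on $\Pi$.
The snake lemma gives an exact sequence
\[
0\to M_{l-1}\to M_l\to M'\to0 .
\]
Locally, $W\otimes\cO$ has a basis $u_1,u_2,\dots$ such that $xu_1,u_2,\dots$ is a
basis of $M'$, where $x$ is an equation of $\Pi$. So $M'$ is locally free, and for
$w\geq1$ there is an exact sequence
\[
0\to\Lambda^wW\otimes\cO(-1)\to\Lambda^wM'\to\Lambda^wM_\Pi\to0 .
\]
Thus $\Lambda^wM'$ is $w$-regular. Finally $\Lambda^wM_l$ is filtered by the
bundles $\Lambda^jM_{l-1}\otimes\Lambda^{w-j}M'$, which are $w$-regular.
\end{proof}

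\begin{num}\label{num:setup}
Fix an integer $\rho$ such that $\Omega^t_X$ is $(t+\rho)$-regular for all $t$.
From now on we assume that
\begin{e quation}\label{eq:bott}
H^i(X,\Omega^t_X(l))=0\qquad\text{for all }i>0,\ t\geq0,\ l\geq d .
\end{equation}
This holds for $d$ large. If $X=\PP^N$ it holds for all $d$, and we take
$\rho=1$.

Put $G=\bigoplus_jH^0(\PP^N,\cO(d_j))$ and $E=\bigoplus_j\cO_X(d_j)$. Put
$M=\bigoplus_jM_{d_j}|_X$. There is an exact sequence
$0\to M\to G\otimes\cO_X\to E\to0$.
\end{num}

\begin{lm}\label{lm:koszul}
Assume $i\geq1$, $l\geq d$ and $l+(i-1)d\geq t+\rho+w-i$. Then
\[
H^i\big(X,\Omega^t_X\otimes\Lambda^wM(l)\big)=0 .
\]
\end{lm}

\begin{proof}
By Lemma~\ref{lm:green}, the sheaf $\Omega^t_X\otimes\Lambda^wM$ is
$(t+\rho+w)$-regular. This settles the case $i=1$. Let $i\geq2$. The cokernel of
$\Lambda^wM\to\Lambda^wG\otimes\cO_X$ is filtered by the bundles
$\Lambda^{w-j}M\otimes\Lambda^jE$ with $j\geq1$. These are sums of bundles
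$\Lambda^{w-j}M(l')$ with $l'\geq d$. The triple $(i-1,\,l+l',\,w-j)$ satisfies
the hypothesis again. We conclude by \eqref{eq:bott} and induction on $i$.
\end{proof}

\subsection{Hodge cohomology}

\begin{num}
Let $S$ be the affine space with $S(k)=G$. Let $Y_S\subset X_S$ be the zero scheme
of the universal equations, and let $S^\sm\subset S$ be the dense open set over
which its fibers are smooth of dimension $n$. As an $X$-scheme, $Y_S$ is the total
space of $M$. Hence $(X_T,Y_T)$ is a smooth pair for every smooth morphism
$T\to S$.
\end{num}

\begin{prop}\label{prop:hodge}
Assume $b\leq n$ and $(e-b)\,d\geq a+b+c+\rho-1$. Then
$H^b(X_T,\Omega^a_{X_T,Y_T})=0$ for every smooth morphism $T\to S$.
\end{prop}

\begin{proof}
The hypothesis remains true if $a$ or $b$ decreases. The sheaf
$\Omega^a_{X_T,Y_T}$ is filtered by pullbacks of the sheaves
$\Omega^{a-j}_{X_S,Y_S}$, tensored with $\Omega^j_{T/S}$. By flat base change and
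the Leray spectral sequence of $X_T\to T$, we may assume $T=S$.

We push forward along the affine morphism $X_S\to X$. The structure sheaf becomes
$\mathcal A=\Sym(G^\vee)\otimes\cO_X$, a direct sum of copies of $\cO_X$. The
ideal $\mathcal I$ of $Y_S$ has a Koszul resolution by the sheaves
$\Lambda^jE^\vee\otimes\mathcal A$, with $1\leq j\leq c$. Filter the forms on
$X_S$ and on $Y_S$ by their degree along $X$. Restriction is surjective on each
graded piece. So $\Omega^a_{X_S,Y_S}$ is filtered by the sheaves
$\Omega_X^{a-w}\otimes\mathcal K_w$, for $0\leq w\leq a$, where
\[
\mathcal K_w=\ker\big(\Lambda^wG^\vee\otimes\mathcal A\to
\Lambda^wM^\vee\otimes\mathcal A/\mathcal I\big).
\]
The sheaf $\mathcal K_w$ maps onto $\Lambda^wM^\vee\otimes\mathcal I$. The kernel
is filtered by the sheaves
$\Lambda^jE^\vee\otimes\Lambda^{w-j}M^\vee\otimes\mathcal A$, with
$1\leq j\leq c$. It is therefore enough to prove that
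\[
H^\beta\big(X,\Omega^u_X\otimes\Lambda^wM^\vee\otimes\Lambda^jE^\vee\big)=0
\qquad\text{for }u\geq0,\ w\leq a,\ 1\leq j\leq c,\ \beta\leq b+j-1 .
\]
This group is Serre dual to a sum of groups
$H^i(X,\Omega_X^{e-u}\otimes\Lambda^wM(l))$ with $i=e-\beta$ and $l\geq jd$. We
have $i\geq e-b-j+1\geq1$, and
\[
l+(i-1)d\ \geq\ (e-b)d\ \geq\ a+b+c+\rho-1\ \geq\ (e-u)+\rho+w-i .
\]
So Lemma~\ref{lm:koszul} applies.
\end{proof}

\subsection{Connectivity}

\begin{df}
For integers $q,s\geq0$, we say that \emph{condition $C(q,s)$} holds if
\[
q-s-1\leq n\qquad\text{and}\qquad(e-q+s+1)\,d\geq q+c+\rho-1 .
\]
\end{df}

This condition remains true if $q$ decreases or $s$ increases. By
Proposition~\ref{prop:hodge}, it implies that $H^b(X_T,\Omega^a_{X_T,Y_T})=0$ for
$a>s$ and $a+b\leq q$. So Proposition~\ref{prop:crys} gives the following.

\begin{thm}\label{thm:integral}
Assume $C(q,s)$, and let $T\to S$ be smooth. Then
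\[
p^sH^q_\crys(X_T,Y_T)\subset\phi\big(H^q_\crys(X_T,Y_T)\big),
\]
and $H^q(X_T,Y_T;\ZZ_p(r))=0$ for all $r>s$.
\end{thm}

\begin{num}\label{num:GM}
\textit{Gauss--Manin modules}.-- Now let $k=\FF_p$ and $X=\PP=\PP^{n+c}$. Consider
a smooth morphism $T\to S^\sm$, and suppose that $T$ is finite \'etale over
$\AA^m$. Let $A$ be the weak completion of a smooth lift of $T$. It is a finite
\'etale $R$-algebra, and $\sigma$ extends uniquely to it \cite{vdP86}. Lifting the
equations, we get a smooth complete intersection $\mathcal Y\subset\PP_A$. Put
$\cH^j=H^j_\dR(\PP_A,\mathcal Y/A)$ and $\delta=d_1\cdots d_c$. We use three known
facts.
\begin{enumerate}
\item The restriction map $H^j_\dR(\PP_A/A)\to H^j_\dR(\mathcal Y/A)$ is bijective
for $j<n$. It is injective with projective cokernel for $j=n$, and injective with
cokernel killed by $\delta$ for $n<j\leq2n$ \cite[XI, Th.~1.5]{SGA7}. So
$\cH^j=0$ for $j\leq n$, the module $V=\cH^{n+1}$ is projective, and
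$\delta\,\cH^j=0$ for $n+1<j\leq2n$.
\item With their Gauss--Manin connections, the modules $\cH^j[1/p]$ are
overconvergent $F$-isocrystals. After completion, their Frobenius is the
crystalline one. There is a Frobenius-equivariant Leray spectral sequence
\[
H^i(\cH^j\otimes\Omega^\bullet_A)[1/p]\Rightarrow H^{i+j}_\rig(\PP_T,Y_T).
\]
See \cite[Th.~5]{Ber86} and \cite[\S\S3, 4]{Tsu03}.
\item The completed de Rham complexes give a Frobenius-equivariant spectral
sequence $H^i(\hat\cH^j\otimes\hat\Omega^\bullet_A)\Rightarrow
H^{i+j}_\crys(\PP_T,Y_T)$ \cite[Ch.~V]{Ber74}.
\end{enumerate}
The module $V$ is projective over $R$. It is free, by the Quillen--Suslin theorem
modulo $p$ and Nakayama's lemma. Since $A$ is \'etale over $R$, we can regard $V$
as a Frobenius module in the sense of \ref{num:module}, with de Rham complex
$D=V\otimes_A\Omega^\bullet_A$.
\end{num}

\begin{thm}\label{thm:rigid}
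Let $k=\FF_p$ and $X=\PP$. Assume $C(q,s)$ and $q\leq2n$. Then for every smooth
morphism $T\to S^\sm$, the slopes of $H^q_\rig(\PP_T,Y_T)$ are at most $s$. This
group is zero if $q\leq n$.
\end{thm}

\begin{proof}
We may assume $T$ connected. Cover it by finitely many affine open sets which are
\'etale over an affine space. Their intersections have the same property. In
characteristic $p$, such a scheme is \emph{finite} \'etale over an affine space
\cite[\S5.2]{Ach17} (see also \cite{Ked05}). The \v Cech spectral sequence
computes our group from groups of degree $q'\leq q$ over these intersections, and
$C(q',s)$ holds. So we may assume that $T$ is as in \ref{num:GM}.

By facts (1) and (2) there, $H^q_\rig(\PP_T,Y_T)=H^i(D[1/p])$ with $i=q-n-1$. In
particular the group is zero for $q\leq n$, and $H^i(D[1/p])$ is finite
dimensional. Let $i\geq0$. By facts (1) and (3), the edge map
\[
\gamma:H^i(\hat D)\to H^q_\crys(\PP_T,Y_T)
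\]
commutes with $\phi$, and its kernel and cokernel are killed by some power
$p^\lambda$.

Let $x\in H^i(\hat D)$ and $t\geq1$. By Theorem~\ref{thm:integral} we have
$p^{st}\gamma(x)=\phi^t(y')$ for some $y'$. Write $p^\lambda y'=\gamma(y)$. Then
$p^{\lambda+st}x-\phi^t(y)$ lies in the kernel of $\gamma$, and so
\[
p^{2\lambda+st}x=\phi^t(p^\lambda y).
\]
Thus \eqref{eq:div} holds with $\kappa=2\lambda$, and
Proposition~\ref{prop:slopes} concludes the proof.
\end{proof}

\begin{num}\label{num:insep}
\textit{Inseparable base change}.-- Let $F$ be the absolute Frobenius of $S^\sm$.
Call a morphism $T\to S^\sm$ \emph{admissible} if it has the form $F^j\circ g$
with $g$ smooth. Raising the coordinates of $\PP$ to the power $p^j$ defines a
finite universal homeomorphism from the pair attached to $g$ to the pair attached
to $F^j\circ g$. By \ref{num:DM}(3), Theorem~\ref{thm:rigid} holds for all
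admissible morphisms.
\end{num}

\begin{cor}\label{cor:absolute}
Let $k=\FF_p$ and $X=\PP$, and assume $c(d-1)\geq2n$. Let $T\to S^\sm$ be
admissible, and let $q\leq2n$. Then the slopes of $H^q_\rig(\PP_T,Y_T)$ are at
most $q-n-1$, and $H^q_\phi(\PP_T,Y_T;r)=0$ for all $r\in\ZZ$.
\end{cor}

\begin{proof}
The hypothesis says that $C(q,q-n-1)$ holds for $n<q\leq2n$. This gives the first
assertion. Suppose that $p^r$ is an eigenvalue on $H^q_\rig(\PP_T,Y_T)$. Then
$r\leq q-n-1$, while $2r\geq q-1$ by \ref{num:weights}. This forces $q\geq2n+1$.
So $1-\phi/p^r$ is bijective in all degrees $q\leq2n$, and we conclude by
\ref{num:DM}(1).
\end{proof}

The same conditions $C(q,q-n-1)$, inserted in Theorem~\ref{thm:integral}, give
point (3) of Theorem~A; for $q\leq n$ one uses $C(n+1,0)$. For a general $X$ they
hold once $d$ is large. This completes the proof of Theorem~A.

\begin{rem}
By \ref{num:DM}(2), the corollary controls all regulators of degree $q<2n$. The
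regulator of any motivic cohomology class of degree $q$ and weight $r$ on $Y_T$
has the form $\sum_jh^j\beta_j$, where $h$ is the hyperplane class and
$\beta_j\in H^{q-2j}_\phi(T,r-j)$.
\end{rem}

\section{Applications}

In \S\S\ref{sec:GV} and \ref{sec:geom} we take $k=\FF_p$ and $X=\PP$, and we fix a
prime $\ell\neq p$. For an admissible morphism $T\to S^\sm$, we write
$\bar H^q_\ell$ for the $\QQ_\ell$-cohomology of the pair $(\PP_T,Y_T)$ over
$\bar\FF_p$. Let $V_\ell$ be the local system of primitive cohomology in degree
$n$ of the fibers of $Y_T\to T$. The weak Lefschetz theorem and the Leray spectral
sequence give
\[
\bar H^q_\ell=H^{q-n-1}(T_{\bar\FF_p},V_\ell)\qquad(q\leq2n).
\]
In particular $\bar H^q_\ell=0$ for $q\leq n$. The group $\bar H^{n+1}_\ell$
embeds in the stalks of $V_\ell$ at a finite set of closed points, so it is pure
of weight $n$.

\subsection{The Abel--Jacobi map}\label{sec:GV}

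\begin{num}
Assume $n=2r-1\geq3$. Let $K$ be the function field of $S$, and let $L$ be a
finitely generated extension of $K$. A cycle $Z$ of codimension $r$ on $Y_L$ has a
class in the continuous cohomology group $H^{2r}(Y_L,\QQ_\ell(r))$. Let
$\mathrm{Fil}^\bullet$ be the Hochschild--Serre filtration of this group
\cite{Jan88}. If $Z$ is homologically trivial, its class lies in $\mathrm{Fil}^1$.
Its \emph{Abel--Jacobi invariant} is the image of this class in
\[
\mathrm{Fil}^1/\mathrm{Fil}^2=H^1\big(L,H^n(Y_{\bar L},\QQ_\ell(r))\big).
\]
\end{num}

\begin{thm}\label{thm:GV}
Assume $(r+c-2)\,d\geq2r+c+1$. Then the Abel--Jacobi invariant of every
homologically trivial cycle of codimension $r$ on $Y_L$ is zero.
\end{thm}

\begin{proof}
Restriction to a finite extension of $L$ is injective on $H^1$ with rational
coefficients. For $j$ large, the compositum $LK^{1/p^j}$ is separable over
$K^{1/p^j}$. So we may assume that $L$ is the function field of a connected
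variety $T$, and that $T\to S^\sm$ is admissible. Extend the cycle $Z$ to $Y_T$ by
taking closures.

Consider the eigenvalue $p^r$, whose weight is $2r=n+1$. By \ref{num:weights} it
does not occur in the cohomology of the pair in degrees $q>n+2$, in either theory.

The hypothesis is exactly $C(n+2,r-1)$, and $n+2\leq2n$. By
Theorem~\ref{thm:rigid} and \ref{num:insep}, the slopes of $H^q_\rig(\PP_T,Y_T)$
are $\leq r-1$ for $q\leq n+2$. Hence $p^r$ does not occur in rigid cohomology at
all, and $\mu(p^r)=0$.

In $\ell$-adic cohomology $p^r$ does not occur for $q\leq n+1$, because these
groups are zero or pure of weight $n$. So $\mu(p^r)$ is, up to sign, the
multiplicity of $p^r$ in $\bar H^{n+2}_\ell$. Thus $p^r$ occurs neither in
$\bar H^{n+1}_\ell$ nor in $\bar H^{n+2}_\ell$. The Hochschild--Serre sequence
over $\FF_p$ now gives
\[
H^{2r+1}(\PP_T,Y_T;\QQ_\ell(r))=0 .
\]
Therefore the class of $Z$ in $H^{2r}(Y_T,\QQ_\ell(r))$ comes from $\PP_T$. On the
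generic fiber it takes the form
\[
\sum_{j=0}^rh^j\beta_j,\qquad\beta_j\in H^{2r-2j}(L,\QQ_\ell(r-j)).
\]
As $Z$ is homologically trivial, $\beta_r=0$. The other terms lie in
$\mathrm{Fil}^2$.
\end{proof}

\begin{ex}
Let $Y\subset\PP^4$ be a hypersurface of degree $d\geq6$ over an algebraically
closed field of characteristic $p$, with coefficients algebraically independent
over $\FF_p$. Then every $1$-cycle of degree zero on $Y$ has trivial $\QQ_\ell$-adic
Abel--Jacobi invariant, over any finitely generated field of definition. The same
holds for homologically trivial cycles of codimension $r$ in dimension $2r-1$,
provided $d\geq4$ when $r=3,4$ and $d\geq3$ when $r\geq5$.
\end{ex}

\subsection{Geometric cohomology}\label{sec:geom}

\begin{prop}\label{prop:ladic}
Assume $n\geq2$ and $c(d-1)\geq2n$. Let $T\to S^\sm$ be admissible.
\begin{enumerate}
\item For the pair $(\PP_T,Y_T)$, we have $\mu(\alpha)=0$ for every Weil number
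$\alpha$ of weight $<2n$.
\item $H^0(T_{\bar\FF_p},V_\ell)=0$, and the weights of
$H^1(T_{\bar\FF_p},V_\ell)$ are $\geq n+2$.
\item Let $q\leq2n$. If the characteristic polynomial of $\phi$ on
$H^q_\rig(\PP_T,Y_T)$ has rational coefficients, this group is zero.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\alpha$ be an eigenvalue of weight $w$ on $H^q_\rig(\PP_T,Y_T)$, with
$q\leq2n$. By Corollary~\ref{cor:absolute} and \ref{num:weights},
\[
v(\alpha)\leq q-n-1<(q-1)/2\leq w/2 .
\]
So the Galois conjugate $p^w/\alpha$ of $\alpha$ is not an eigenvalue in any
degree $\leq2n$. This proves (3). Weights $w<2n$ only occur in degrees $\leq2n$,
and $\mu(\alpha)=\mu(p^w/\alpha)$. This proves (1).

In $\ell$-adic cohomology, the weight $n$ can only occur in $\bar H^{n+1}_\ell$,
and the weight $n+1$ only in $\bar H^{n+2}_\ell$. So (2) follows from (1).
\end{proof}

\subsection{Griffiths groups}

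From now on $k$ is algebraically closed of characteristic $p$, and $K=k(S)$. The
next proof is the one of \cite{Nor93}, with Theorem~\ref{thm:integral} in place of
the complex connectivity theorem.

\begin{thm}\label{thm:griffiths}
Let $1\leq r<n$. Assume \eqref{eq:bott} and $C(2r+1,r-1)$; both hold for $d$
large. Let $Z\in\CH^r(X)$ have non-zero class in $H^{2r}_\crys(X)_\QQ$. Then no
non-zero multiple of $Z|_{Y_{\bar K}}$ is algebraically equivalent to zero.
\end{thm}

\begin{proof}
Suppose the contrary. Then there are a smooth connected projective curve $C$ over
$\bar K$, points $a,b\in C$ and a class $\Gamma\in\CH^r(Y\times C)_\QQ$ with
$\Gamma_a-\Gamma_b=Z|_Y$. A sufficiently high Frobenius twist of $(C,a,b)$ is
defined over $K^\sep$. Purely inseparable field extensions and relative Frobenius
maps induce bijections on rational Chow groups. So we may assume that all these
data are defined over $K^\sep$.

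Spread them out, and replace $Z$ by a multiple. We obtain an \'etale morphism
$T\to S$ with $T$ non-empty, a smooth projective family of connected curves
$\mathcal C\to T$ with sections $a$ and $b$, and a class
$\Gamma\in\CH^r(Y_{\mathcal C})$ such that
\[
a^*\Gamma-b^*\Gamma=Z|_{Y_T}.
\]
Both $T$ and $\mathcal C$ are smooth over $S$. By Theorem~\ref{thm:integral}, the
restriction map on $H^{2r}(-,\ZZ_p(r))$ is bijective for the pairs $(X_T,Y_T)$ and
$(X_{\mathcal C},Y_{\mathcal C})$. So $\cl(\Gamma)$ extends to a class $\gamma$ on
$X_{\mathcal C}$, and $a^*\gamma-b^*\gamma=\cl(Z)$ on $X_T$.

Restrict to a closed point $t\in T$ and pass to rational crystalline cohomology.
The curve $\mathcal C_t$ is connected. By the K\"unneth formula, a class on
$X\times\mathcal C_t$ has the same restriction to $X\times\{a(t)\}$ and to
$X\times\{b(t)\}$. So the crystalline class of $Z$ is zero, a contradiction.
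\end{proof}

\begin{ex}
Let $X$ be a smooth quadric of dimension $2r\geq6$. Let $Z$ be the difference of
two $r$-planes from opposite rulings. Its class is non-zero, since its
self-intersection is $\pm2$. Take $r<n<2r-1$ and $d$ large. Then $Y_{\bar K}$ is a
complete intersection in projective space, with $H^{2r-1}(Y_{\bar K},\QQ_\ell)=0$
and $H^{2r}(Y_{\bar K},\QQ_\ell)$ of dimension one. The cycle $Z|_Y$ has degree
zero, so it is homologically trivial. It has infinite order in the Griffiths group,
although the target of the Abel--Jacobi map is zero. So Nori's examples exist in
every characteristic.
\end{ex}

\subsection{Degrees of subvarieties}

Paulsen conjectures that $d$ divides the degree of every positive-dimensional
subvariety of a very general complex hypersurface of dimension $n$ and degree
$d\geq2n$. He proves this for a set of degrees of positive density \cite{Pau22}.
Integral connectivity gives a $p$-primary analogue for all $n$, with the same
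bound.

\begin{thm}\label{thm:degree}
Let $X=\PP^{n+c}$, and assume $c(d-1)\geq2n-1$. Let $p^a$ be the largest power of
$p$ dividing $\delta=d_1\cdots d_c$. Then $p^a$ divides the degree of every
positive-dimensional closed subvariety of $Y_{K^\sep}$.
\end{thm}

\begin{proof}
Let $Z$ be such a subvariety, of codimension $r$. We may assume $1\leq r\leq n-1$.
The hypothesis then implies $C(2r+1,r-1)$. Spread $Z$ out to a flat family over an
\'etale $S^\sm$-scheme $T$. By Theorem~\ref{thm:integral}, its class in
$H^{2r}(Y_T,\ZZ_p(r))$ comes from $X_T$. At a closed point $t\in T$, the
crystalline class of $Z_t$ is therefore $\lambda h^r$ with $\lambda\in W(k)$.
Multiplying by $h^{n-r}$ and taking the trace gives $\deg Z=\lambda\delta$.
\end{proof}

\begin{rem}
This does not prove the complex conjecture. A curve specialized from
characteristic zero may only be defined over an inseparable extension of $K$, and
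the reduction of \ref{num:insep} is not available with integral coefficients.
\end{rem}

\end{document}
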